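# Circular and Semicircle Laws for the Permanental Roots of Random Matrices with Arbitrary Entry Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract**—This paper studies the roots of the permanental polynomial $\operatorname{per}(z\mathbf I-\mathbf X)$ of a large random matrix. Fyodorov conjectured in 2006 that they are uniform on the unit disc for the Ginibre ensemble, and semicircular on the imaginary axis for the Gaussian orthogonal and unitary ensembles. We prove these conjectures for every entry distribution with zero mean and unit variance, including discrete ones. The matrix with independent entries may also have a diagonal mean of arbitrary rank. The main step is to show that the logarithm of the squared permanent agrees, to leading order, with the logarithm of its expectation. In particular, the permanent of an $n\times n$ random sign matrix has modulus $\sqrt{n!}\,\exp(O(\sqrt{n\log n}))$ in probability, which improves the recent lower bound $e^{-Cn}\sqrt{n!}$.

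## I. Introduction

The permanent counts perfect matchings and gives the transition amplitudes of noninteracting bosons [1]. Substituting it for the determinant in the characteristic polynomial produces the permanental polynomial. Fyodorov [2] computed correlation functions of this polynomial for several random matrix ensembles and conjectured the limiting density of its roots. For the Ginibre ensemble he predicted the uniform law on the unit disc. For the Gaussian orthogonal and unitary ensembles (GOE and GUE) he predicted the semicircle law, rotated onto the imaginary axis.

Considerable work has addressed the size of a single random permanent. Tao and Vu [3] proved that a random sign matrix has permanent of modulus $n^{(1/2+o(1))n}$ with high probability, and Kwan and Sauermann [4] treated symmetric matrices. Recently, Chen [5] improved the lower bound of [3] to $e^{-Cn}\sqrt{n!}$. Koehler and Leung [6] studied the zeros of a different polynomial, in which the variable is added to every entry.

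The bounds of [3]–[5] do not determine the root distribution, which requires $\log|\operatorname{per}(z\mathbf I-\mathbf X)|$ up to an error $o(n)$. For eigenvalues, this precision comes from singular values, as in the general circular law [7]. The permanent is not unitarily invariant, so that route is closed. Han and Song [8] recently obtained inhomogeneous circular laws for eigenvalues by a second-moment method, under a continuity condition on the entries. We know of no earlier proof of Fyodorov's conjectures, and of no such law for non-Gaussian entries.

In this paper, we build on an idea of Zhang, Jin, Wong, Zhu and Matthaiou [9]. To evaluate rates of fading channels with arbitrary-rank means, they move the expectation inside the logarithm. They bracket the error between an arithmetic and a harmonic mean, and estimate it through normalized variances. We make the same replacement for the squared permanent. Its harmonic mean can vanish, so we use power means of order tending to zero. The results are as follows:

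- For independent entries and a diagonal mean, $\log|\operatorname{per}|^2=\log\mathbb E|\operatorname{per}|^2+o(n)$ in probability. With a finite fourth moment, the error is $O(\sqrt{n\log n})$.
- The permanental roots obey the circular law whenever the entries have zero mean and unit variance. We also identify the limit under a diagonal mean, and prove a local law under a fourth moment.
- For Hermitian Wigner matrices with finite variance, the roots almost surely obey the rotated semicircle law.

Several tools are borrowed. Combining a second-moment bound with concentration goes back to Frieze [10], and we use the entropy method [11]. Small-ball estimates under row exposure appear in [5]. Our treatment of the last rows adapts the heavy-minor argument of [3]. Auxiliary Gaussian variables are used for permanents in [2] and for matchings in [12].

Section II defines the ensembles. Section III establishes the limit laws, Section IV evaluates some examples, and Section V concludes. The lemmas are proved in the appendices.

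*Notation*—We write $[n]=\{1,\dots,n\}$, and $\mathbf M_{I,J}$ for the submatrix with rows $I$ and columns $J$. The Laplacian is $\nabla^2$. The statement $Z_n=O_P(b_n)$ means that $Z_n/b_n$ is tight. Constants $c,C>0$ depend only on the entry distribution unless indicated otherwise, and $n$ is taken sufficiently large.

## II. Matrix Model

### A. Random Matrix Ensembles

Let $\xi$ be a complex random variable with $\mathbb E\xi=0$ and $\mathbb E|\xi|^2=1$, and let $\xi_{ij}$ be independent copies.

*1) Independent Entries:* Let $[\mathbf X]_{ij}=\xi_{ij}/\sqrt n$ and
$$\mathbf M=\mathbf D+\mathbf X,\qquad P=\operatorname{per}\mathbf M, \tag{1}$$
where $\mathbf D=\operatorname{diag}(d_1,\dots,d_n)$ is deterministic. With $t_i=|d_i|^2$, define
$$\Lambda(\mathbf D)=\max_{q\ge0}\Big\{\sum_{i=1}^n\log(t_i+q)-nq\Big\}. \tag{2}$$
The maximum is attained in $[0,1]$, so $-n\le\Lambda\le\sum_i\log(1+t_i)$. In particular,
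$$\frac1n\Lambda(z\mathbf I)=\begin{cases}|z|^2-1,&|z|\le1,\\ \log|z|^2,&|z|>1.\end{cases} \tag{3}$$

*2) Hermitian Matrices:* Let $\mathbf H$ be Hermitian with $H_{ij}=\xi_{ij}/\sqrt n$ for $i<j$. The variables $\sqrt nH_{ii}$ are real, i.i.d. and independent of the rest, with mean zero and fixed finite variance $\sigma_0^2$. This model includes the GOE and the GUE.

### B. Permanental Roots

For an $n\times n$ matrix $\mathbf B$, the polynomial $\operatorname{per}(z\mathbf I-\mathbf B)$ is monic of degree $n$. The empirical measure of its roots is
$$\mu_{\mathbf B}=\frac1{4\pi n}\nabla^2\log|\operatorname{per}(z\mathbf I-\mathbf B)|^2. \tag{4}$$

Let $\mu_{\sf rs}$ be the law of $\mathrm iS$, where $S$ has density $\sqrt{4-x^2}/(2\pi)$ on $[-2,2]$. On $\Omega=\mathbb C\setminus[-2\mathrm i,2\mathrm i]$, its Cauchy transform $G(z)$ is the solution of $G(z+G)=1$ with $|G|<1$. Integrating $G$ gives
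$$U_{\sf rs}(z)\triangleq\int\log|z-\lambda|^2\,d\mu_{\sf rs}(\lambda)=-\log|G|^2-\operatorname{Re}G^2,\qquad z\in\Omega. \tag{5}$$

We use the following compactness theorem [13, Thm. 4.1.9]. A sequence of subharmonic functions that is locally uniformly bounded above either tends to $-\infty$ locally uniformly, or has a subsequence converging in $L^1_{\rm loc}$ to a subharmonic function.

## III. Analysis of the Permanental Roots

We start with two general lemmas. The first justifies exchanging logarithm and expectation.

**Lemma 1:** Let $V\ge0$ be a function of at most $n$ independent random elements, with $\mathbb EV=1$. Let $\mathbb E_i$ and $\mathbb P_i$ refer to the $i$th element with the others fixed. Put $Y_i=V/\mathbb E_iV$, with $Y_i=1$ when $\mathbb E_iV=0$. Suppose that, almost surely, for all $i$ and $y>0$,
$$\mathbb P_i(Y_i\le y)\le C_0(y^{1/4}+n^{-1/6}),\qquad \mathbb P_i(Y_i\le n^{-5})\le n^{-3}. \tag{6}$$
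Suppose also that $\mathbb EV^s\ge e^{-\Delta}$ at $s=\sqrt{\Delta/n}$, where $1\le\Delta\le n/4$. Then, with $C$ depending only on $C_0$,
$$\mathbb P(V\le e^{-x})\le C\sqrt{n\Delta}/x,\qquad 0<x\le n^2. \tag{7}$$

*Proof:* See Appendix A. ∎

The second is a standard passage from logarithms to zeros.

**Lemma 2:** Let $f_n\not\equiv0$ be random entire functions and let $b_n\ge\sqrt n$. Suppose that, for each $R$, we have $\mathbb E|f_n(w)|\le e^{C_Rb_n}$ on $|w|\le R$ for large $n$. Suppose that $b_n^{-1}\log|f_n(w)|^2\to U(w)$ in probability for each $w$, with $U$ continuous. Then the zero counting measure of $f_n$, divided by $b_n$, converges vaguely in probability to $\nabla^2U/(4\pi)$.

*Proof:* See Appendix B. ∎

### A. Independent Entries

Three further lemmas are needed. The first compares moments of the permanent.

**Lemma 3:** For every diagonal $\mathbf D$,
$$e^{\Lambda}\le\mathbb E|P|^2\le e(n+1)e^{\Lambda}. \tag{8}$$
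Let $\xi'=f(\xi)$ have zero mean, unit variance and finite fourth moment, with $\gamma=\mathbb E\,\xi\overline{\xi'}>0$. Then there is $C_f\ge1$, independent of $n$ and $\mathbf D$, such that
$$\mathbb E|P|^{2s}\ge C_f^{-1}\gamma^{4n}n^{-8}e^{s\Lambda},\qquad 0<s\le\tfrac12. \tag{9}$$

*Proof:* See Appendix C. ∎

For discrete entries, $P$ need not satisfy (6). We therefore set aside the last $m=\lceil n^{1/3}\rceil$ rows and consider
$$N=\sum_{|J|=n-m}|\operatorname{per}\mathbf M_{[n-m],J}|^2. \tag{10}$$

**Lemma 4:** If $\max_i|d_i|\le n$, then $V=N/\mathbb EN$, as a function of the first $n-m$ rows, satisfies (6). The constant $C_0$ depends only on the law of $\xi$.

*Proof:* See Appendix D. ∎

**Lemma 5:** Conditionally on the first $n-m$ rows, $|P|^2\ge n^{-4m}N$ with probability $1-o(1)$, uniformly in those rows and in $\mathbf D$.

*Proof:* See Appendix E. ∎

*1) Size of the Permanent:* We can now determine the exponential order of $P$.

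**Theorem 1:** For any sequence of diagonal matrices with $\max_i|d_i|\le n$,
$$\frac1n\big(\log|\operatorname{per}(\mathbf D+\mathbf X)|^2-\Lambda(\mathbf D)\big)\to0\quad\text{in probability}. \tag{11}$$
If $\mathbb E|\xi|^4<\infty$, the difference in parentheses is $O_P(\sqrt{n\log n})$.

*Proof:* By (8) and Markov's inequality, $\log|P|^2\le\Lambda+3\log n$ with probability tending to one.

For the lower bound, expand $P$ along the last $m$ rows. Each row has at most one entry with nonzero mean. Hence the products $\prod_{i>n-m}M_{i\sigma(i)}$ are orthogonal for distinct injections $\sigma$. Every entry has second moment at least $1/n$, and row $i$ has total second moment $1+t_i\le n^3$. Therefore
$$n^{-m}N\le\mathbb E\big[|P|^2\,\big|\,\text{first }n-m\text{ rows}\big]\le n^{3m}N. \tag{12}$$
Together with (8), this gives $n^{-3m}e^\Lambda\le\mathbb EN\le n^{2m}e^\Lambda$.

Fix $f$ as in Lemma 3 and put
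$$\Delta=8n\log(1/\gamma)+16\log n+2\log C_f.$$
Conditional Jensen's inequality, (9) and (12) yield $\mathbb EV^s\ge n^{-5ms}e^{-\Delta/2}$ for $s\le1/2$. At $s=\sqrt{\Delta/n}$ we have $5ms\log n\le\Delta/2$. Thus, provided $\Delta\le n/4$, Lemmas 1, 4 and 5 give
$$\mathbb P\big(\log|P|^2<\Lambda-x-7m\log n\big)\le C\sqrt{n\Delta}/x+o(1) \tag{13}$$
for $0<x\le n^2$, with $C$ independent of $f$.

If $\mathbb E|\xi|^4<\infty$, take $\xi'=\xi$. Then $\gamma=1$ and $\Delta=O(\log n)$, which proves the second claim.

In general, let $\xi'$ be $\xi\mathbf 1_{\{|\xi|\le K\}}$, centered and scaled to unit variance. Then $\gamma$ is real and tends to $1$ as $K\to\infty$. For fixed $\delta>0$, take $x=\delta n$ in (13), let $n\to\infty$, and then let $K\to\infty$. This proves (11). ∎

Setting $\mathbf D=\mathbf 0$ and using Stirling's formula gives the next result.

**Corollary 1:** With probability tending to one, $|\operatorname{per}(\xi_{ij})_{i,j\le n}|=\sqrt{n!}\,e^{o(n)}$. For random signs, and for any law with a finite fourth moment,
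$$|\operatorname{per}(\xi_{ij})_{i,j\le n}|=\sqrt{n!}\,\exp\big(O_P(\sqrt{n\log n})\big).$$

The constant $C$ in the bound $e^{-Cn}\sqrt{n!}$ of [5] may thus be taken arbitrarily small.

*2) Distribution of the Roots:* We next apply Theorem 1 at every point of the plane.

**Theorem 2:** Let $\mathbf A=\operatorname{diag}(a_1,\dots,a_n)$ be deterministic. Suppose that $n^{-1}\sum_i|a_i|^2$ is bounded and that $n^{-1}\sum_i\delta_{a_i}$ converges weakly to $\nu$. Then $\mu_{\mathbf A+\mathbf X}$ converges weakly in probability to the probability measure $\nabla^2U_\nu/(4\pi)$, where
$$U_\nu(z)=\max_{q\ge0}\Big\{\int\log(|z-a|^2+q)\,d\nu(a)-q\Big\}. \tag{14}$$

*Proof:* Restricting $q$ to $[\delta,1+\delta]$ changes (14) and $\Lambda/n$ by at most $\delta$, because the logarithmic terms increase with $q$. On this interval the functions being maximized converge uniformly, by weak convergence and the second-moment bound. Hence $U_\nu$ is continuous and $\Lambda(z\mathbf I-\mathbf A)/n\to U_\nu(z)$ for every $z$.

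Apply Theorem 1 with $\mathbf D=z\mathbf I-\mathbf A$ and with $-\xi$ in place of $\xi$. Lemma 2 with $b_n=n$ then gives vague convergence, its moment hypothesis following from (8). Finally,
$$\int\log|z-a|^2d\nu(a)\le U_\nu(z)\le\log\Big(1+\int|z-a|^2d\nu(a)\Big).$$
The mean of $U_\nu$ on $|z|=R$ is therefore $\log R^2+O(1)$ as $R\to\infty$. By Jensen's formula the limit has mass one, so the convergence is weak. ∎

For $\mathbf A=\mathbf 0$, the Laplacian of (3) gives the first conjecture.

**Corollary 2:** For every $\xi$ with zero mean and unit variance, $\mu_{\mathbf X}$ converges weakly in probability to the uniform law on the unit disc.

The rate in Theorem 1 also permits shrinking discs.

**Corollary 3:** Let $\mathbb E|\xi|^4<\infty$ and $|z_0|<1$. Suppose that $r_n\to0$ and $r_n(n/\log n)^{1/4}\to\infty$. The number of permanental roots of $\mathbf X$ within distance $r_n$ of $z_0$, divided by $nr_n^2$, tends to one in probability.

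*Proof:* Take $b_n=nr_n^2$ and
$$f_n(w)=\operatorname{per}\big((z_0+r_nw)\mathbf I-\mathbf X\big)\,e^{-n(|z_0|^2-1)/2-nr_n\bar z_0w}.$$
By (3), (8) and Theorem 1, Lemma 2 applies with $U(w)=|w|^2$. ∎

### B. Hermitian Matrices

Here the limit has a connected complement and no interior, and an upper bound turns out to suffice.

**Lemma 6:** Uniformly on compact subsets of $\Omega$,
$$\mathbb E|\operatorname{per}(z\mathbf I-\mathbf H)|\le\exp\big(nU_{\sf rs}(z)/2+o(n)\big).$$

*Proof:* See Appendix F. ∎

**Theorem 3:** Almost surely, $\mu_{\mathbf H}$ converges weakly to $\mu_{\sf rs}$.

*Proof:* Put $v_n=n^{-1}\log|\operatorname{per}(z\mathbf I-\mathbf H)|^2$. Integrate Lemma 6 over small rational discs in $\Omega$. Markov's inequality, the Borel–Cantelli lemma and the submean inequality show that, almost surely,
$$\limsup_{n\to\infty}\ \sup_{\mathcal K}\,(v_n-U_{\sf rs})\le0$$
for every compact $\mathcal K\subset\Omega$. By the maximum principle on large discs, $v_n$ is locally uniformly bounded above on $\mathbb C$.

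The polynomial is monic, so the mean of $v_n$ on $|z|=R$ is at least $\log R^2$. Hence no subsequence tends to $-\infty$, and $(v_n)$ is precompact in $L^1_{\rm loc}$.

Let $v$ be a subharmonic limit point. Then $v\le U_{\sf rs}$ on $\Omega$. For $R>2$, the mean of $U_{\sf rs}$ on $|z|=R$ equals $\log R^2$. Integration over annuli therefore gives $v=U_{\sf rs}$ almost everywhere on $|z|>2$.

The subharmonic function $v-U_{\sf rs}\le0$ thus attains its maximum on the connected set $\Omega$, and so vanishes there. Consequently $v_n\to U_{\sf rs}$ in $L^1_{\rm loc}$, and (4) completes the proof. ∎

This establishes the GOE and GUE conjectures.

## IV. Numerical Examples

The values below come from the closed-form expressions. No simulation is involved.

For a centered matrix with independent entries, a fraction $r^2$ of the roots lies asymptotically in $|z|\le r\le1$. For a Wigner matrix, the limiting fraction with $|\operatorname{Im}z|\le1$ is $1/3+\sqrt3/(2\pi)\approx0.609$. As a check on the rotation, the two coefficients after the leading one show that the roots $\lambda_k$ satisfy
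$$\sum_k\lambda_k^2=\sum_iH_{ii}^2-\sum_{i\ne j}|H_{ij}|^2.$$
Their mean square therefore tends to $-1$, in agreement with $\mu_{\sf rs}$.

Next, let half of the diagonal means equal $a>0$ and half equal $-a$. The maximizer in (14) is zero outside the region
$$|z-a|^{-2}+|z+a|^{-2}>2,$$
so the limit is supported on the closure of this region. The region contains the origin exactly when $a<1$. For $a=2$ it meets the real axis in approximately $1.276<|x|<2.715$.

## V. Conclusion

We proved Fyodorov's conjectures on permanental roots for all entry distributions with zero mean and unit variance. For independent entries, the expected squared permanent determines the typical exponential order, also in the presence of a diagonal mean of arbitrary rank. We do not claim that the error $\sqrt{n\log n}$ is optimal, and it does not give polynomial anticoncentration of the kind conjectured in [1]. Non-diagonal means and almost sure convergence in Theorem 2 are not addressed.

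## Appendix A: Proof of Lemma 1

Write $\operatorname{Ent}F=\mathbb EF\log F-\mathbb EF\log\mathbb EF$. For functions of independent elements, $\operatorname{Ent}F\le\sum_i\mathbb E\operatorname{Ent}_iF$ [11, Ch. 4].

Fix $0<s\le1/2$ and write $Y=Y_i$. Since $-a\log a\le1-a$,
$$\operatorname{Ent}_iY^s\le\mathbb E_i\varphi(s\log Y),\qquad \varphi(v)=ve^v-e^v+1.$$
We have $\varphi(v)\le v^2e^v/2$ for $v\ge0$, and $\varphi(v)\le\min(1,v^2/2)$ for $v\le0$.

The event $Y\ge1$ contributes at most $Cs^2\mathbb E_iY=Cs^2$. The event $Y\le n^{-5}$ contributes at most $n^{-3}$. By (6), the remaining event contributes at most
$$s^2\int_0^{5\log n}v\,C_0(e^{-v/4}+n^{-1/6})\,dv\le Cs^2.$$
Also by (6), $Y$ exceeds a positive constant with probability at least $1/2$, so $\mathbb E_iY^s\ge c$. By homogeneity of entropy and summation over $i$,
$$\operatorname{Ent}V^s\le Cn(s^2+n^{-3})\,\mathbb EV^s.$$

The logarithm of the power mean, $L(s)=s^{-1}\log\mathbb EV^s$, therefore satisfies
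$$L'(s)=\frac{\operatorname{Ent}V^s}{s^2\,\mathbb EV^s}\le Cn(1+n^{-3}s^{-2}).$$
At $s_1=\sqrt{\Delta/n}$, the hypothesis gives $L(s_1)\ge-\sqrt{n\Delta}$. Integrating down to $s_0=n^{-2}$ gives $L(s_0)\ge-C\sqrt{n\Delta}$. Hence $\mathbb EV^{s_0}\ge1-Cs_0\sqrt{n\Delta}$.

Since $(V^{s_0}-1)^+\le s_0V$, it follows that $\mathbb E(1-V^{s_0})^+\le Cs_0\sqrt{n\Delta}$. On the event $V\le e^{-x}$ with $x\le n^2$, we have $1-V^{s_0}\ge s_0x/2$. Markov's inequality gives (7).

## Appendix B: Proof of Lemma 2

Let $v_n=b_n^{-1}\log|f_n|^2$. Markov's inequality and the Borel–Cantelli lemma give, almost surely and for large $n$,
$$\int_{|w|\le R}|f_n|\le\pi R^2e^{(C_R+1)b_n}.$$
By the submean inequality, $v_n$ is almost surely locally uniformly bounded above.

By Fubini's theorem, every subsequence has a further subsequence along which, almost surely, $v_n\to U$ almost everywhere. The compactness theorem upgrades this to convergence in $L^1_{\rm loc}$. Taking Laplacians proves the claim.

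## Appendix C: Proof of Lemma 3

*Second moments.* Expanding in the diagonal gives
$$P=\sum_{I\subset[n]}\Big(\prod_{i\notin I}d_i\Big)\operatorname{per}\mathbf X_{I,I}.$$
Let $P'$ be formed in the same way from the entries $f(\xi_{ij})$. Let $Q$ be exponential with mean $1/n$, so that $\mathbb EQ^k=k!/n^k$. Distinct monomials are orthogonal and $\gamma\le1$, so
$$\mathbb E|P|^2=\mathbb E\prod_i(t_i+Q),\qquad \mathbb EP\overline{P'}=\mathbb E\prod_i(t_i+\gamma Q)\ge\gamma^n\mathbb E|P|^2. \tag{15}$$

Restricting to $Q\ge q$, with $q$ the maximizer in (2), gives the lower bound in (8). With $\theta=n/(n+1)$, every $x\ge0$ satisfies
$$\prod_i(t_i+x)\le\theta^{-n}\prod_i(t_i+\theta x)\le e^{1+\Lambda+n\theta x}. \tag{16}$$
Since $\mathbb Ee^{n\theta Q}=n+1$, the upper bound follows.

*Fourth moment.* Let $\kappa=\mathbb E|\xi'|^4\ge1$. Expand the four factors of $|P'|^4$, labelled $a\in[4]$. A term consists of sets $I_a$ and permutations $\sigma_a$ of $I_a$.

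Suppose that a random entry is used by exactly the labels in $B$. If $|B|=1$, the term has mean zero. If $|B|=2,3,4$, the entry contributes a factor of modulus at most $v_B=n^{-1},\ \kappa n^{-3/2},\ \kappa n^{-2}$, respectively.

A surviving term is determined by the following data:

- For each $i$, the set $A_i=\{a:i\in I_a\}$.
- Two partitions of each $A_i$ into blocks of size at least two, recording which labels share an entry in row $i$ and in column $i$.
- For each $B$, a bijection between the rows having block $B$ and the columns having block $B$.

Let $Q_B$, $|B|\ge2$, be independent circular complex Gaussians of variance $v_B$. The identity $\mathbb EQ_B^k\overline{Q_B}^{\,l}=\delta_{kl}\,k!\,v_B^k$ counts the bijections with their weights. Hence
$$\mathbb E|P'|^4\le\mathbb E\prod_iF_i,\qquad F_i=\sum_{A\subset[4]}|d_i|^{4-|A|}\Big|\sum_{\pi}\prod_{B\in\pi}Q_B\Big|^2,$$
where $\pi$ ranges over the partitions of $A$ into blocks of size at least two.

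Put $x=\frac12\sum_{|B|=2}|Q_B|^2$, $y=\sum_{|B|=3}|Q_B|^2$ and $w=|Q_{[4]}|$. Since $|Q_{12}Q_{34}+Q_{13}Q_{24}+Q_{14}Q_{23}|\le x$,
$$F_i\le t_i^2+2t_ix+\sqrt{t_i}\,y+(x+w)^2\le(t_i+x+w+y^{2/3})^2.$$
The last step uses $\sqrt t\,y\le2ty^{2/3}+y^{4/3}$.

The variables $x,y,w$ are independent. The variable $2nx$ is a sum of six independent unit exponentials. The laws of $nw$ and $ny^{2/3}$ do not depend on $n$ and have all exponential moments. Applying (16), we obtain
$$\mathbb E|P'|^4\le C_\kappa n^6e^{2\Lambda},\qquad C_\kappa\ge1. \tag{17}$$

*Fractional moments.* Let $p=Pe^{-\Lambda/2}$. By (15), (17) and Hölder's inequality with exponents $4/3$ and $4$,
$$\mathbb E|p|^{4/3}\ge\gamma^{4n/3}(C_\kappa n^6)^{-1/3}.$$
With $\alpha=1/(3-3s)\in(1/3,2/3]$, Hölder's inequality also gives
$$\mathbb E|p|^{4/3}\le(\mathbb E|p|^{2s})^{\alpha}(\mathbb E|p|^2)^{1-\alpha}.$$
Using (8), we conclude that $\mathbb E|p|^{2s}\ge\gamma^{4n}(C_\kappa n^6)^{-1}(e(n+1))^{-2}$. This is (9).

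## Appendix D: Proof of Lemma 4

*Two anticoncentration facts.* Let $\tilde\xi$ be an independent copy of $\xi$, and choose $c_1>0$ with $p_1=\mathbb P(|\xi-\tilde\xi|\ge2c_1)>0$. Then $\mathbb P(|\xi-a|<c_1)^2\le1-p_1$. Hence, for some $c>0$,
$$\mathbb P(|\xi-a|\ge c)\ge c\quad\text{for all }a\in\mathbb C. \tag{18}$$

Next, let $\mathbf b,\mathbf v_j$ be vectors in a Euclidean space, and let $\xi_j$ be independent copies of $\xi$. Suppose that $L$ disjoint groups of indices each satisfy $\sum_j\|\mathbf v_j\|^2\ge\rho^2$. We claim that
$$\mathbb P\Big(\Big\|\mathbf b+\sum_j\xi_j\mathbf v_j\Big\|<c\rho\Big)\le CL^{-1/2}. \tag{19}$$

Let $\mathbf u_l$ be the random sum over group $l$, and let $\tilde{\mathbf u}_l$ be an independent copy. With probability at least $p_1/2$, the indices with $|\xi_j-\tilde\xi_j|\ge2c_1$ carry at least a fraction $p_1/2$ of the group's sum $\sum_j\|\mathbf v_j\|^2$. The differences $\xi_j-\tilde\xi_j$ are symmetric, so we may insert random signs. A Rademacher sum of vectors has fourth moment at most three times its squared second moment. The Paley–Zygmund inequality thus gives
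$$\mathbb P\big(\|\mathbf u_l-\tilde{\mathbf u}_l\|\ge c_1\sqrt{p_1}\,\rho\big)\ge p_1/24.$$

Condition on all these pairs and on the ungrouped variables, and choose one member of each pair at random. Kleitman's theorem [14] states that, for $k$ vectors of norm at least $r$, at most $\binom{k}{\lfloor k/2\rfloor}$ signed sums lie in an open ball of radius $r$. The conditional probability in (19) is therefore at most $(k+1)^{-1/2}$, where $k$ counts the well-separated pairs. This count dominates a binomial variable with parameters $L$ and $p_1/24$. Averaging proves (19). We take the same $c$ in (18) and (19).

*First bound in (6).* Fix $i\le n-m$ and condition on the rows in $I=[n-m]\setminus\{i\}$. Put
$$\psi(J)=\operatorname{per}\mathbf M_{I,J},\qquad N_I=\sum_{|J|=|I|}|\psi(J)|^2.$$
We may assume $N_I>0$, since otherwise $\mathbb E_iN=0$. Expansion along row $i$ gives $N=\|\mathbf b+\sum_j\xi_{ij}\mathbf v_j\|^2$, where
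$$\mathbf v_j(J')=n^{-1/2}\psi(J'\setminus j)\mathbf 1_{\{j\in J'\}},\qquad \mathbf b=\sqrt n\,d_i\mathbf v_i.$$
Each $J$ omits $m+1$ columns. Hence
$$\sigma^2\triangleq\sum_j\|\mathbf v_j\|^2=\frac{(m+1)N_I}{n},\qquad \|\mathbf v_j\|^2\le\frac{N_I}n\le\frac{\sigma^2}m.$$

For any integer $1\le L\le m$, greedy grouping produces at least $L/3$ groups, each of mass at least $\sigma^2/(2L)$. Taking $L$ of order $\min(m,\varepsilon^{-2})$ in (19) gives
$$\mathbb P_i(\sqrt N\le\varepsilon\sigma)\le C(\varepsilon+m^{-1/2}).$$

Rescale so that $\mathbb E_iN=\|\mathbf b\|^2+\sigma^2=1$. It suffices to treat $y\le1/16$. If $\sigma\ge y^{1/4}$, use the last display with $\varepsilon=y^{1/4}$. Otherwise $\|\mathbf b\|^2\ge3/4$, and $N\le y$ forces the random part to have norm at least $1/2$. This has probability at most $4\sigma^2\le4\sqrt y$.

*Second bound in (6).* For fixed $J$ and $j\notin J$,
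$$\operatorname{per}\mathbf M_{I\cup\{i\},J\cup\{j\}}=M_{ij}\psi(J)+\sum_{k\in J}M_{ik}\,\psi\big((J\cup\{j\})\setminus\{k\}\big). \tag{20}$$
Given $(M_{ik})_{k\in J}$, these quantities are independent for different $j$. By (18), each has modulus at least $cn^{-1/2}|\psi(J)|$ with probability at least $c$.

Thus all of them fail with probability at most $(1-c)^m$. By Markov's inequality, with probability at least $1-2(1-c)^m$, the sets $J$ with a successful extension carry at least half of $N_I$. Each extended set arises from at most $n$ sets $J$, so $N\ge c^2N_I/(2n^2)$ on this event. Since $\mathbb E_iN\le(1+n^2)N_I$, the second bound follows.

## Appendix E: Proof of Lemma 5

For a column set $F$ with $|F|\le m$, put $a(F)=\operatorname{per}\mathbf M_{[n-|F|],[n]\setminus F}$. Thus $a(\emptyset)=P$. Choose $F_0$ of size $m$ with $|a(F_0)|^2\ge n^{-m}N$. Call $F$ *heavy* if
$$|a(F)|\ge(c/n)^{m-|F|}|a(F_0)|.$$
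It suffices to show that $\emptyset$ is heavy with probability $1-o(1)$. We expose the remaining rows in order, and fix an integer $r$.

*Step 1: Many disjoint heavy sets of size $r$.* Suppose $F$ is heavy, and condition on the entries of the next row outside $F$. As in (20), the sets $F\setminus\{j\}$, $j\in F$, are heavy independently, each with probability at least $c$.

Fix $B\subset F_0$ with $|B|=2r$. Starting from $F_0$, delete one column at each step so as to remain heavy. Prefer a column outside $B$, and stop if no deletion is possible. The probability of stopping before reaching size $r$ is at most $\sum_{k>r}(1-c)^k$.

Call a step *wasted* if $F\setminus B$ is nonempty but none of its columns can be deleted. When $|F\setminus B|=k$, this has probability at most $(1-c)^k$, and any other step reduces $k$. The expected number of wasted steps is therefore at most
$$\sum_{k\ge1}\frac{(1-c)^k}{1-(1-c)^k}\le c^{-2}.$$
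If the final set of size $r$ is not contained in $B$, more than $r$ steps were wasted. Hence $B$ contains a heavy set of size $r$ with probability at least $1-C/r$.

Apply this to $\lfloor m/(2r)\rfloor$ disjoint blocks $B$. By Markov's inequality, with probability at least $1-2C/r$, at least half of them contain such a set.

*Step 2: The last $r$ rows.* Suppose there are $L$ disjoint heavy sets $F_l$ of a common size $k\ge1$. Choose $j_l\in F_l$, put $g=\lfloor\sqrt L\rfloor$, and form $g$ groups of $g$ sets.

Within one group, the vector $(a(F_l\setminus\{j_l\}))_l$ is an affine function of the next row. The coefficient vector of its variable $\xi_{ij_l}$ has norm at least $n^{-1/2}|a(F_l)|$. By (19), with probability at least $1-Cg^{-1/2}$, some coordinate has modulus at least $c(ng)^{-1/2}\min_l|a(F_l)|$. Since $g\le n$, the corresponding set is heavy.

By Markov's inequality, at least $g/2$ groups succeed with probability at least $1-2Cg^{-1/2}$. If $k>1$, this gives at least $g/2$ disjoint heavy sets of size $k-1$. If $k=1$, it shows that $\emptyset$ is heavy.

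Iterate $r$ times. For fixed $r$, all the successive counts tend to infinity with $m$. The total failure probability is thus at most $2C/r+o(1)$. Letting $r\to\infty$ completes the proof.

## Appendix F: Proof of Lemma 6

Replacing $\mathbf H$ by $-\mathbf H$, we consider $p(z)=\operatorname{per}(z\mathbf I+\mathbf H)$. Fix $K$ and write
$$|\xi_{ij}|^2=1+\beta_{ij}+\chi_{ij},$$
where $\beta_{ij}$ and $\chi_{ij}$ are the centered parts of $|\xi_{ij}|^2$ on $\{|\xi_{ij}|\le K\}$ and on its complement. Then $\mathbb E\beta_{ij}^2\le K^2$ and $\mathbb E|\chi_{ij}|\le\varepsilon$, where $\varepsilon\to0$ as $K\to\infty$.

Expand $p$ in cycles. Let $W(w)$ be the same expansion with $z$ replaced by $w$ and with the weight of each 2-cycle replaced by $(\beta_{ij}+\chi_{ij})/n$. For a real Gaussian $g$ with mean zero and variance $1/n$, the moment $\mathbb E(z+g)^k$ is the sum over matchings on $k$ vertices with edge weight $1/n$ and unmatched-vertex weight $z$. Therefore, with $G=G(z)$,
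$$p(z)=\mathbb E_gW(z+g)=e^{-nG^2/2}\,\mathbb E_g\big[e^{-nGg}\,W(G^{-1}+g)\big]. \tag{21}$$
The second equality shifts the contour by $G$ and uses $z+G=G^{-1}$.

Let $W_T(w)$ be the corresponding expansion on a vertex set $T$, using only the weights $\beta_{ij}/n$ for 2-cycles. Group its terms by their underlying undirected graph. Each graph is a vertex-disjoint union of loops, single edges and cycles of length $\ell\ge3$, and uncovered vertices have weight $w$.

Distinct graphs give orthogonal terms, because some edge or loop occurs in only one of them and has mean zero. The three kinds of component have second moments at most $\sigma_0^2/n$, $K^2/n^2$ and $4n^{-\ell}$. By the exponential formula, the graphs covering $k$ specified vertices have total second moment at most
$$\frac{k!}{n^k}\,[x^k]\,\frac{e^{\sigma_0^2x+K^2x^2/2}}{(1-x)^2}\le C_K(k+1)\frac{k!}{n^k}.$$
With $Q$ as in Appendix C, it follows that
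$$\mathbb E|W_T(w)|^2\le C_Kn\,\mathbb E(|w|^2+Q)^{|T|}.$$

Now use $u\le|G|^{-2}\exp(|G|^2u-1)$. For $|T|=n-2j$, this yields
$$\mathbb E|W_T(w)|^2\le\frac{C_Kn}{1-|G|^2}\,|G|^{-2n}\exp\big(n(|Gw|^2-1)+2j\big).$$

To recover $W$, sum over matchings of $j$ edges carrying weights $\chi_e/n$, each multiplied by $W_T$ on the remaining vertices. These factors are independent, and there are at most $(n^2/2)^j/j!$ such matchings. The triangle inequality gives
$$\mathbb E|W(w)|\le\Big(\frac{C_Kn}{1-|G|^2}\Big)^{1/2}e^{2\varepsilon n}\,|G|^{-n}\exp\Big(\frac n2(|Gw|^2-1)\Big).$$

At $w=G^{-1}+g$, we have $|Gw|^2-1=2g\operatorname{Re}G+|G|^2g^2$. The linear term cancels the modulus of $e^{-nGg}$ in (21), and $\mathbb E_ge^{n|G|^2g^2/2}=(1-|G|^2)^{-1/2}$. By (5),
$$\mathbb E|p(z)|\le\frac{C_K\sqrt n}{1-|G|^2}\,e^{2\varepsilon n}\,e^{nU_{\sf rs}(z)/2}.$$
On compact subsets of $\Omega$, $|G|$ stays bounded away from one. Since $\varepsilon$ can be made arbitrarily small, the lemma follows.
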